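\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Lines with at most three points in the complex plane]{Quadratically Many Lines with at Most Three Points in the Complex Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that $n$ points in $\CC^2$, at most $\ell$ of which are collinear, determine at least $cn(n-\ell)$ lines passing through exactly two or three of the points, where $c>0$ is an absolute constant. This order of growth is optimal; the inequalities of Hirzebruch and Langer guarantee only linearly many such lines. It follows that the lines determined by a non-collinear set contain at most $4-c$ points on average, and that the Harbourne constants of complex line arrangements are bounded away from $-4$.
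\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a set of $n$ points in the plane, not all on one line, and let $t_k$ be the number of lines containing exactly $k$ points of $S$, for $k\geq2$. In the real plane, the Sylvester-Gallai theorem asserts that $t_2>0$. Melchior's inequality \cite{Melchior} gives much more: over half of the lines determined by $S$ contain just two or three points.

In $\CC^2$ there are non-collinear sets with $t_2=0$, called \textit{Sylvester-Gallai configurations}. The known ones are the Fermat configurations, which lie on three lines, and two sporadic sets of Klein and Wiman. Cohen \cite{C1} restricted the configurations lying on concurrent lines, and later proved that a large configuration lying mostly on a curve of bounded degree is a Fermat configuration \cite{C2}.

For arbitrary sets in $\CC^2$, the substitute for the Sylvester-Gallai theorem is Hirzebruch's inequality \cite{H}, which implies $t_2+t_3>0$. Its strongest form comes from the work of Langer \cite{Langer}; see \cite{Z} for the combinatorial consequences.

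\begin{theorem}[Langer, 2003]\label{thm:langer}
If at most $2n/3$ points of $S\subset\CC^2$ are collinear, then
\begin{equation*}
t_2+\frac34t_3\geq n+\sum_{k\geq5}\frac{k(k-4)}4\,t_k .
\end{equation*}
\end{theorem}

Since $t_4$ does not appear, this inequality allows almost every line to contain exactly four points, with $t_2+t_3$ as small as $n$. It therefore gives quadratically many lines with at most \textit{four} points \cite{Z}, and leaves open whether four can be replaced by three. Kroeker \& Lund \cite{KL} recently found quadratically many two-point lines for sets in $\CC^3$ that are far from planar, but for planar sets we know of no superlinear bound on $t_2+t_3$. Our main theorem gives the correct order of growth.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. If $S\subset\CC^2$ has $n$ points, at most $\ell$ of which are collinear, then
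\begin{equation*}
t_2+t_3\geq c\,n(n-\ell).
\end{equation*}
\end{theorem}

A set with $\ell$ points on a line determines at most $1+n(n-\ell)$ lines in all. So the bound is optimal up to the value of $c$, and it says that \textit{a positive proportion of the lines determined by any non-collinear set in $\CC^2$ contain at most three points}. Neither term on the left can be dropped: the Fermat configurations have $t_2=0$, and generic sets have $t_3=0$.

The proof starts from the elementary approach to Theorem \ref{thm:langer} of de Borbon \& Panov \cite{dBP} and Kroeker \& Lund \cite{KL}, which is related to the design matrix method of \cite{DSW}. That approach shows that in a counterexample, almost every line carries four points in a balanced position. We prove that the cross ratios of these quadruples are spread out, so that many of them are transcendental in the limit. A piece of the configuration of bounded size can then be deformed in a way that changes its cross ratios. On the other hand, when we magnify the dual line arrangement near a well chosen vertex, it converges to a translation invariant measure on lines, and a positivity argument shows that this limit is rigid.

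Several of these steps have precedents. Bounded pieces of dense arrangements were studied by Solymosi \cite{Solymosi}, and deformations preserving collinearities by Dvir, Garg, Oliveira \& Solymosi \cite{DGOS}. Our proof of translation invariance follows the idea of the Darmois-Skitovich theorem \cite{KLR}, and our positivity argument is a local version of the Hodge index theorem. The proof uses compactness, and gives no numerical value for $c$.

Theorem \ref{thm:main} improves several bounds that come from Hirzebruch's inequality. The \textit{Harbourne constant} of an arrangement of $n$ lines with $t_k$ points of multiplicity $k$ is $(n^2-\sum k^2t_k)/\sum t_k$. It was introduced by Bauer et al.\ \cite{BNC} in connection with the bounded negativity conjecture. They proved that over $\CC$ it is at least $-4$, and the smallest known value is $-225/67$.

\begin{corollary}\label{cor}
There is an absolute constant $c>0$ such that the following hold.
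\begin{enumerate}[label=(\alph*)]
\item The lines determined by a non-collinear set in $\CC^2$ contain at most $4-c$ points on average.
\item Every complex line arrangement has Harbourne constant at least $-4+c$.
\item Any $n$ points in $\CC^2$ satisfy $t_4\leq(\frac1{12}-c)n^2$.
\item Every complex Sylvester-Gallai configuration on $n$ points has $t_3\geq cn^2$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\ell$ be the largest number of collinear points, and suppose first that $\ell\leq2n/3$. Theorem \ref{thm:langer} gives $\sum_{k\geq5}(k-4)t_k\leq\frac45t_2+\frac35t_3$, so $\sum(4-k)t_k\geq\frac25(t_2+t_3)$. Now (a), (c) and (d) follow from Theorem \ref{thm:main} and the identity $\sum\binom k2t_k=\binom n2$.

Suppose instead that $\ell>2n/3$, and let $j=n-\ell\geq1$. Then $\sum(k-2)t_k\leq\ell-2+\binom j2$ and $\sum t_k\geq1+j\ell-\binom j2$, so the average in (a) is at most $3$. Also $t_4\leq1+\frac13\binom j2$, which gives (c) for large $n$; for bounded $n$ use $t_4\leq n(n-1)/12$. Part (d) is vacuous by \eqref{eq:heavy} below.

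Finally, the Harbourne constant equals $(n-\sum kt_k)/\sum t_k$. It is zero for a pencil, and otherwise (b) follows from (a) by duality.
\end{proof}

We do not prove the conjecture, stated in \cite{C1,C2}, that all large Sylvester-Gallai configurations are Fermat configurations. We return to it in \S\ref{sec:conclusion}.

\section{Proof of the theorem}

\subsection{Simplest case: equality in Langer's inequality}\label{sec:simple}
We first recall the proof of Theorem \ref{thm:langer} from \cite{dBP,KL}, keeping the error term. We represent points of $\PP\CC^2$ by unit vectors $v\in\CC^3$, and write $P_v=vv^*$ for the orthogonal projection onto $v$. The following is a case of Barthe's theorem \cite{Barthe}; see \cite[Lemma 2.1]{KL}.

\begin{lemma}\label{lem:barthe}
Suppose that at most $2n/3$ of the $n\geq3$ points of $S$ are collinear, and let $\eta>0$. After a projective automorphism, all eigenvalues of $\sum_{v\in S}P_v$ are at most $n/3+\eta$.
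\end{lemma}

In this position $\sum_{v,v'\in S}|\langle v,v'\rangle|^2=\tr(\sum P_v)^2\leq n^2/3+\eta n$. Consider a line through $k\geq2$ points of $S$, spanning a plane $W\subset\CC^3$. Define its \textit{defect} $D$ to be the squared Frobenius norm of $\sum P_v-\frac k2P_W$, where the sum is over these $k$ points and $P_W$ is the projection onto $W$. The ordered pairs of distinct points on this line contribute $k^2/2-k+D$ to the sum above. Adding over all lines and using $\sum k(k-1)t_k=n^2-n$, we obtain
\begin{equation}\label{eq:defect}
\sum_{\text{lines}}\Big(\frac{k(k-4)}6+D\Big)\leq\eta n-\frac{2n}3 .
\end{equation}
Dropping $D$ and letting $\eta\to0$ proves Theorem \ref{thm:langer}.

The lines that contribute nothing to \eqref{eq:defect} have $k=4$ and $D=0$. We call four unit vectors in a two-dimensional Hermitian space \textit{tight} if their projections satisfy $P_1+P_2+P_3+P_4=2I$. Four concurrent lines are tight if their unit normals are. Let $s_{ij}^2=1-\tr(P_iP_j)=\det(P_i+P_j)$, so that $s_{ij}$ is the sine of the angle between the lines. Taking determinants in $P_1+P_2=2I-P_3-P_4$, and traces against $P_1$, gives
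\begin{equation}\label{eq:tight}
s_{12}=s_{34},\quad s_{13}=s_{24},\quad s_{14}=s_{23},\qquad s_{12}^2+s_{13}^2+s_{14}^2=2 .
\end{equation}
If the four lines are distinct, their cross ratio $\chi$ satisfies
\begin{equation}\label{eq:cross}
|\chi|=\frac{s_{12}s_{34}}{s_{13}s_{24}},\qquad |1-\chi|=\frac{s_{14}s_{23}}{s_{13}s_{24}},\qquad s_{13}^2=\frac2{1+|\chi|+|1-\chi|}.
\end{equation}
In particular, if $\chi$ is algebraic then so is $s_{13}$. Also, $\chi$ is real only if the triangle with sides $s_{12}^2,s_{13}^2,s_{14}^2$ is degenerate, which means that two of the lines are orthogonal.

We will need the following simple obstruction.

\begin{lemma}\label{lem:finite}
Consider a finite set of lines in $\CC^2$ in which every crossing point lies on exactly four lines, and these four lines are tight. Then there is at most one crossing point.
\end{lemma}
\begin{proof}
Suppose that there are $q$ lines and at least one crossing point. For a line $L$, let $P_L$ be the projection onto its normal, let $X_L=P_L-I/2$, and let $a_L$ be the number of lines parallel to $L$, including $L$. There are $(q-a_L)/3$ crossing points on $L$, and the four matrices $X$ at each of them sum to zero. Hence
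\begin{equation*}
\sum_{L'}X_{L'}=a_LX_L-\frac{q-a_L}3X_L=\frac{4a_L-q}3X_L .
\end{equation*}
If this sum were nonzero, all $X_L$ would be real multiples of one matrix, and there would be at most two directions. So $a_L=q/4$ for every $L$. There are thus four parallel classes of equal size $a$, and each crossing point lies on a line of each class. In suitable coordinates three of the classes are $x\in A$, $y\in B$ and $x+y\in C$, where $A+B\subset C$. Ordering $\CC$ lexicographically shows $|A+B|\geq2a-1$, so $a=1$.
\end{proof}

\begin{remark}\label{rmk:eisenstein}
Finiteness is needed here. Let $\omega=e^{2\pi i/3}$. The lines on which one of $x$, $y$, $x+y$, $x-\omega y$ takes a value in $\ZZ[\omega]$ form a locally finite arrangement with only quadruple points, studied by Hirzebruch \cite{H2}. These quadruples are tight for a suitable Hermitian form. So Theorem \ref{thm:main} cannot be proved by a purely local argument. The feature of this example that we will rule out globally is that its cross ratios are algebraic.
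\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}
The proof has three stages. We first show that the dual arrangement of a counterexample is well behaved at small scales, and deduce that many limiting cross ratios are transcendental. We then magnify the arrangement to obtain a translation invariant limit. Finally, we show that a deformation which changes the cross ratios is incompatible with this limit. The letter $C$ denotes absolute constants.

\subsubsection*{Proof setup}
We may take $\ell$ to be the largest number of collinear points. If $\ell>2n/3$, each point off the longest line is joined to that line by at least $\ell-(n-\ell)$ two-point lines, so
\begin{equation}\label{eq:heavy}
t_2\geq(n-\ell)(2\ell-n)\geq n(n-\ell)/3 .
\end{equation}
Thus if the theorem fails, there is a sequence of sets with $\ell\leq2n/3$ and $(t_2+t_3)/n^2\to0$. Theorem \ref{thm:langer} forces $n\to\infty$. We pass to subsequences freely. Put each set in the position of Lemma \ref{lem:barthe} with $\eta=1/2$. By \eqref{eq:defect},
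\begin{equation}\label{eq:near}
\sum_{k\neq4}k^2t_k=o(n^2),\qquad\sum_{\text{lines}}D=o(n^2).
\end{equation}

From now on we work with the dual arrangement, which consists of the lines $L_v=\{z:\langle z,v\rangle=0\}$ for $v\in S$. Its crossing points, or \textit{vertices}, correspond to the lines determined by $S$. We use the metric $d(z,w)=(1-|\langle z,w\rangle|^2)^{1/2}$ and write $B(w,r)$ for closed balls. Then $d(z,L_v)=|\langle z,v\rangle|$, and the sine of the angle between $L_v$ and $L_{v'}$ is $s(L_v,L_{v'})=d(v,v')$. If $L$ and $L'$ cross at $y$, then expanding the component of $z$ orthogonal to $y$ in the basis dual to the two normals gives
\begin{equation}\label{eq:crossing}
d(z,y)\leq\frac{d(z,L)+d(z,L')}{s(L,L')}.
\end{equation}

Give each vertex a \textit{mass} $m$ equal to the number of ordered pairs of lines crossing there. The total mass is $n(n-1)$. For a line $L$, let $m_L$ be the measure on $L$ that counts the crossings of the other lines with $L$. Let $h(w,r)$ be the number of lines within distance $r$ of $w$, so that $m(B(w,r))\leq h(w,r)^2$.

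The map $w\mapsto P_w$ embeds our metric in $\RR^9$, up to a constant factor. The Besicovitch covering theorem \cite[Chapter 2]{Mattila} therefore gives two estimates for every finite measure and every $t>0$.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} For $f\geq0$, the centers of balls on which $f$ has average greater than $t$ have measure at most $Ct^{-1}\int f$.
\item\label{M2} The points of a set $E$ that are centers of balls in which $E$ has density less than $t$ have measure at most $Ct$ times the total measure.
\end{enumerate}

\begin{definition}
Let $\eta_n,\gamma_n\to0$. A vertex $w$ is
\begin{itemize}
\item \textit{good} if it lies on exactly four lines and has defect at most $\eta_n^2$;
\item \textit{regular} if it is good and, for each line $L$ through $w$ and each $r$, good vertices carry at least half of $m_L(B(w,r))$;
\item \textit{typical} if it is regular and, for each $r$, the vertices that are not regular carry at most a fraction $\gamma_n$ of $m(B(w,r))$.
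\end{itemize}
\end{definition}

By \eqref{eq:near} and \ref{M1}, if $\eta_n$ and $\gamma_n$ tend to zero slowly enough, then typical vertices carry all but $o(n^2)$ of the mass. We assume $\eta_n,\gamma_n\leq1/4$. A good vertex has mass $12$.

At a good vertex $y$, the four lines $L'$ satisfy $\sum s(L',M)^2\geq2-\eta_n$ for every line $M$, and $\sum d(z,L')^2\geq(2-\eta_n)d(z,y)^2$ for every point $z$. Discarding one term, we get the following.
\begin{enumerate}[label=(T)]
\item\label{T} Let $L$ be a line through a good vertex $y$. For every line $M$, some line $L'\neq L$ through $y$ has $s(L',M)\geq1/2$. For every point $z$, some line $L''\neq L$ through $y$ has $d(z,L'')\geq d(z,y)/2$.
\end{enumerate}

To \textit{magnify} at a point $w$ and scale $r$, we move $w$ to $[0:0:1]$ by a unitary map and dilate the standard affine chart by $1/r$. Lines remain lines, and as $r\to0$ the metric $d/r$ and the angles converge to the Euclidean ones on bounded sets.

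\subsubsection*{Counting lines near a vertex}

\begin{lemma}\label{lem:count}
Let $w$ be regular, let $r>0$, and let $h=h(w,r)$.
\begin{enumerate}[label=(\alph*)]
\item Each line through $w$ contains at least $h/144$ good vertices of $B(w,4r)$.
\item We have $m(B(w,10r))\geq h^2/144$.
\item For every point $z$, at least $h/144$ lines pass within $4r$ of $w$ and have distance at least $d(z,w)/4$ from $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \ref{T} and \eqref{eq:crossing}, each of the $h$ lines crosses some line through $w$ within $B(w,2r)$. So some line $L_0$ through $w$ has $m_{L_0}(B(w,2r))\geq h/4$. By regularity, $L_0$ contains at least $h/24$ good vertices in this ball. Let $L$ be any line through $w$. At each of these vertices choose a line $L'\neq L_0$ with $s(L',L)\geq1/2$. These lines are distinct and cross $L$ within $B(w,4r)$. Using regularity again gives (a).

For (b), fix a line $L$ through $w$, and let $M$ be one of the $h$ lines. At each vertex from (a), choose $L'\neq L$ with $s(L',M)\geq1/2$. These lines are distinct and cross $M$ within $B(w,10r)$.

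For (c), choose $L$ through $w$ with $d(z,L)\geq d(z,w)/2$. At each vertex $y$ from (a), choose $L''\neq L$ with $d(z,L'')\geq d(z,y)/2\geq d(z,w)/4$.
\end{proof}

For a regular vertex $w$ and an integer $N\geq2$, let $r_N(w)$ be the least $r$ such that $B(w,r)$ contains at least $N$ regular vertices. A set of diameter less than $r$ contains at most $N$ regular vertices with $r_N\geq r$. A ball of radius $R\geq r$ can be covered by $C(R/r)^4$ such sets. In particular, for fixed $N$ and $r$, only boundedly many regular vertices have $r_N\geq r$.

We say that a typical vertex $w$ is \textit{$(N,H)$-controlled} if
\begin{equation*}
h(w,t\,r_N(w))\leq H\sqrt N\,t^5\quad\text{for all }t\geq1 .
\end{equation*}

\begin{lemma}\label{lem:control}
For $H\geq200$, at most $Cn^2/H^2$ typical vertices fail to be $(N,H)$-controlled.
\end{lemma}
\begin{proof}
Let $w$ be such a vertex and let $r=r_N(w)$. Choose $R=R_w\geq r$ to maximize $h(w,R)/R^5$, and let $h_w=h(w,R)$. Then
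\begin{equation}\label{eq:maximal}
h_w>H\sqrt N\,(R/r)^5,\qquad h(w,tR)\leq t^5h_w\quad\text{whenever }tR\geq r .
\end{equation}
The points at distance less than $R/10$ from $w$ have small mass. If $R/10\geq r$, this mass is at most $10^{-10}h_w^2$. Otherwise it is at most $24N\leq24h_w^2/H^2$, because $w$ is typical. By Lemma \ref{lem:count}(b), the annulus
\begin{equation*}
A_w=\{z:R/10\leq d(z,w)\leq10R\}
\end{equation*}
has mass at least $h_w^2/200$. The number of vertices in question is therefore at most $\int F\,dm$, where
\begin{equation*}
F(z)=\sum_{w\,:\,z\in A_w}\frac{200}{h_w^2}.
\end{equation*}
We show that $F(z)\leq C/H^2$ for each $z$.

Group the terms by $j=\lfloor\log_2R_w\rfloor$, and let $a_j$ be the least $h_w$ in a nonempty group $j$. For each $w$ in the sum, Lemma \ref{lem:count}(c) gives at least $h_w/144$ lines whose distance from $z$ is between $R_w/40$ and $14R_w$. These ranges are disjoint when the values of $j$ differ by $11$ or more. On the other hand, $h(z,14R_w)\leq24^5h_w$ by \eqref{eq:maximal}. Hence
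\begin{equation*}
\sum_{j'\leq j,\ j'\equiv j\ (\mathrm{mod}\ 11)}a_{j'}\leq Ca_j .
\end{equation*}
These partial sums must grow geometrically in each residue class. Since every $a_j$ exceeds $H\sqrt N$, we get $\sum_j1/a_j\leq C/(H\sqrt N)$.

Now split group $j$ according to $i=\lfloor\log_2(R_w/r_N(w))\rfloor\geq0$. The vertices with given $i$ and $j$ lie in $B(z,20\cdot2^j)$ and have $r_N(w)\geq2^{j-i-1}$, so there are at most $C2^{4i}N$ of them. Each has $h_w\geq H\sqrt N\,2^{5i}$ and $h_w\geq a_j$. Therefore
\begin{equation*}
F(z)\leq\sum_j\sum_{i\geq0}\frac{C2^{4i}N}{H\sqrt N\,2^{5i}a_j}\leq\frac C{H^2}.\qedhere
\end{equation*}
\end{proof}

\subsubsection*{Many cross ratios are transcendental}
After passing to a subsequence, the uniform probability measure on $S$ converges weakly to a measure $\pi_S$ on $\PP\CC^2$.

\begin{lemma}\label{lem:atoms}
The measure $\pi_S$ has no atoms.
\end{lemma}
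\begin{proof}
Suppose it has an atom. Then a positive proportion of the pairs of lines have angle $o(1)$. By Lemma \ref{lem:control}, for a fixed large $H$ and all large $n$ there is a $(2,H)$-controlled vertex $w$ lying on two lines $L_1,L_2$ with $s(L_1,L_2)=o(1)$. Let $r=r_2(w)$. The ball $B(w,4r)$ meets boundedly many lines, so it has bounded mass. Since $w$ is typical, all vertices in this ball are good once $n$ is large.

There is a good vertex at distance $r$ from $w$. By \ref{T}, it lies on a line $M$ that misses $w$ and has $s(M,L_1)\geq1/2$. This line crosses $L_1$ at a point $a\in B(w,2r)$, and crosses $L_2$ at a different point at distance $o(r)$ from $a$.

Label the vertices and lines meeting $B(w,4r)$, and pass to a subsequence on which all ratios of distances between them, and all ratios of these distances to $r$, converge in $[0,\infty]$. Among the vertices at distance $o(r)$ from $a$, choose a closest pair $y_0,y_1$, and let $\delta=d(y_0,y_1)=o(r)$. Magnify at $y_0$ and scale $\delta$. The lines within distance $O(\delta)$ of $y_0$ converge to a finite set of lines in $\CC^2$. By the choice of $\delta$, distinct vertices within distance $O(\delta)$ of $y_0$ have distinct limits.

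Distinct lines also have distinct limits. Indeed, suppose $L$ and $L'$ have the same limit. One of $y_0,y_1$ differs from the point $L\cap L'$. By \ref{T}, it lies on a line that misses $L\cap L'$ and has sine at least $1/2$ with $L$. This line crosses $L$ and $L'$ at two vertices at distance $o(\delta)$ from each other, which is impossible.

Each crossing point of the limiting lines is thus the limit of a single good vertex, and lies on exactly four lines, which are tight. The limits of $y_0$ and $y_1$ are two such points. This contradicts Lemma \ref{lem:finite}.
\end{proof}

\begin{lemma}\label{lem:omega}
There are $\beta>0$ and a compact set $\Omega\subset\CC$ of non-real transcendental numbers with the following property. For each neighborhood $U$ of $\Omega$ and all large $n$, the good vertices whose four lines have cross ratio in $U$, in some order, have mass at least $\beta n^2$.
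\end{lemma}
\begin{proof}
Choose a random good vertex and order its lines randomly. Along a subsequence, the four corresponding points of $S$ converge in law to a random tight quadruple $(v_1,v_2,v_3,v_4)$, in which each pair has law $\pi_S\otimes\pi_S$. By Lemma \ref{lem:atoms}, the four points are almost surely distinct. Also, only countably many projective lines have positive $\pi_S$-measure, so almost surely no two of the points are orthogonal. The cross ratio $\chi$ is therefore almost surely non-real.

Regard $\pi_S$ as a measure on Hermitian matrices through $v\mapsto P_v$. Let $A$ be a real affine subspace of least dimension with $\pi_S(A)>0$. It has positive dimension, and its proper affine subspaces are null. For all but at most one $P\in A$, the affine function $Q\mapsto\tr(PQ)$ is not constant on $A$, so its level sets in $A$ are null. Hence $s_{13}$ has no atoms on the event $P_{v_1},P_{v_3}\in A$. By \eqref{eq:cross}, $\chi$ is transcendental with positive probability. Inner regularity now gives a compact set $\Omega$ of non-real transcendental numbers that contains $\chi$ with positive probability. The lemma follows from weak convergence.
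\end{proof}

Transcendence enters the proof through the next lemma.

\begin{lemma}\label{lem:deform}
For each $M$ there is a finite set $\Lambda_M$ of algebraic numbers with the following property. Any arrangement of at most $M$ lines in $\PP\CC^2$ has an analytic one-parameter deformation that preserves all concurrences, and in which every concurrent quadruple with cross ratio outside $\Lambda_M$ has a cross ratio with nonzero derivative.
\end{lemma}
\begin{proof}
There are finitely many patterns of concurrences. The labeled arrangements with a given pattern form a quasi-projective variety over $\QQ$. Partition it into finitely many smooth irreducible varieties defined over $\overline\QQ$. On each of these, the cross ratio of a concurrent quadruple is a regular function defined over $\overline\QQ$. It has finitely many critical values, all algebraic; if it is constant, we count its value as critical. Let $\Lambda_M$ be the set of all these values. At a given arrangement, the cross ratios outside $\Lambda_M$ have nonzero differentials on the part containing it. Choose a tangent vector killed by none of them, and an analytic arc in that direction.
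\end{proof}

\subsubsection*{Choosing where to magnify}
We want a ball in which the directions of the lines at a vertex are nearly independent of the position of the vertex. Fix a sequence of continuous functions $\psi:(\PP\CC^2)^4\to[-1,1]$ that is dense among all such functions. At a good vertex, let $\bar\psi$ be the average of $\psi$ over the orderings of the four corresponding points of $S$. Put $\bar\psi=0$ at other vertices.

\begin{lemma}\label{lem:homog}
After passing to a subsequence, the following holds for each $\psi$ in our sequence, each $H,K\geq1$ and each $\varepsilon>0$, provided that $N$ is large and $n$ is large in terms of $N$. For all but $\varepsilon n^2$ of the $(N,H)$-controlled vertices $w$, with $r=r_N(w)$, there is a number $b\in[-1,1]$ such that
\begin{equation*}
\Big|\int\varphi\,(\bar\psi-b)\,dm\Big|\leq\varepsilon N
\end{equation*}
for every $\varphi$ supported in $B(w,Kr)$ with $|\varphi|\leq1$ and Lipschitz constant at most $K/r$.
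\end{lemma}
\begin{proof}
Take a randomly translated dyadic grid in $\RR^9$. For $J\geq0$, partition the vertices according to the maximal dyadic cubes of mass at most $2^J$, leaving any remaining vertex as a singleton. These partitions become coarser as $J$ grows. Let $\psi_J$ be the conditional expectation of $\bar\psi$ on the $J$th partition. Let $e_J=\EE\psi_J^2$, where the expectation is over the grid and a vertex chosen according to mass. Then $e_J$ decreases with $J$, and $\EE(\psi_J-\psi_{J'})^2=e_J-e_{J'}$ for $J\leq J'$. Pass to a subsequence on which $e_J$ converges for every $J$ and $\psi$.

Let $J=\lfloor\frac12\log_2N\rfloor$ and $J'=\lceil2\log_2N\rceil$. Then $\EE|\psi_J-\psi_{J'}|\to0$ as $n\to\infty$ and then $N\to\infty$. We replace $\bar\psi$ by a constant in three steps. Throughout, a controlled vertex has $m(B(w,tr))\leq H^2t^{10}N$ for $t\geq1$.

First we replace $\bar\psi$ by $\psi_J$. Fix a small $\theta>0$. The parts of diameter at most $\theta r$ change the integral by at most $2K\theta H^2(K+1)^{10}N$ in total. The number of larger parts meeting $B(w,Kr)$ is bounded in terms of $K$ and $\theta$, and each has mass at most $\sqrt N$.

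Next we replace $\psi_J$ by $\psi_{J'}$. By \ref{M1}, outside an event of small probability, the average of $|\psi_J-\psi_{J'}|$ is small on every ball centered at $w$.

Finally, fix $K'$ much larger than $K$. We may assume $K'r$ is small. With probability at least $1-CK/K'$ over the grid, $B(w,Kr)$ lies in one dyadic cube of side between $K'r$ and $2K'r$. For large $N$ this cube has mass at most $N^2\leq2^{J'}$. So $\psi_{J'}$ is constant on $B(w,Kr)$, and we let $b$ be its value. Choosing $\theta$ and $K'$ first, then $N$, and then $n$ proves the lemma.
\end{proof}

Let $\beta'>0$ be so small that the exceptional set in \ref{M2}, with $t=\beta'$, has mass at most $\beta n^2/2$. Fix $H$ so large that the exceptional vertices in Lemma \ref{lem:control} have mass at most $\beta n^2/4$.

For each $k$ we now choose, in this order, a large $N=N_k$, a neighborhood $U_k$ of $\Omega$, a large $n$, and a vertex $w_k$. We take $U_k$ within distance $1/k$ of $\Omega$ and disjoint from $\Lambda_M$, where $M=\lceil5^5H\sqrt N\rceil$. Lemmas \ref{lem:control}, \ref{lem:omega} and \ref{lem:homog} let us arrange that $N_k\to\infty$ and that the following hold, with $r=r_N(w_k)$.
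\begin{enumerate}[label=(\roman*)]
\item\label{i} The vertex $w_k$ is $(N,H)$-controlled, and $r\leq1/k$.
\item\label{ii} Good vertices with a cross ratio in $U_k$ carry at least a fraction $\beta'$ of the mass of $B(w_k,r)$. In particular they have mass at least $12\beta'N$.
\item\label{iii} The conclusion of Lemma \ref{lem:homog} holds at $w_k$ for the first $k$ functions $\psi$, with $K=k$ and $\varepsilon\leq1/k$.
\end{enumerate}

Magnify at $w_k$ and scale $r$, assuming as we may that the unitary maps converge. From here on we work in $\CC^2$, and $B(t)$ denotes the open Euclidean ball of radius $t$ about the origin. Let $\rho_k$ give weight $N^{-1/2}$ to each line. Let $\Theta_k$ give weight $1/(2N)$ to each tuple $(z,L_1,L_2,L_3,L_4)$ consisting of a good vertex and an ordering of its lines. By \ref{i}, along a subsequence these measures converge vaguely to measures $\rho$ and $\Theta$ of polynomial growth. Let $m_\infty$ be the marginal of $\Theta$ in $z$. These limits have four properties.
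\begin{itemize}
\item The measure $\Theta$ is symmetric in the four lines and is carried by tight quadruples.
\item On non-parallel pairs, the marginal of $\Theta$ in $(L_1,L_2)$ is $\rho\otimes\rho$. This holds because $w_k$ is typical, so that vertices which are not good have negligible mass.
\item By \ref{iii}, $\Theta=m_\infty\otimes\nu$, where $\nu$ is a probability measure on quadruples of directions.
\item By \ref{ii}, $\nu$ gives positive mass to quadruples of distinct directions with cross ratio in $\Omega$. These directions do not merge in the limit, by \eqref{eq:tight} and \eqref{eq:cross}.
\end{itemize}

\subsubsection*{The limit is translation invariant}
For each direction $x$ choose a unit normal $u_x$ measurably, and let $p_x(z)=\langle z,u_x\rangle$. We give the line $p_x=y$ the coordinates $(x,y)$.

\begin{lemma}\label{lem:lebesgue}
We have $\rho=\mu(dx)\,dy$, where $\mu$ is a finite measure on directions and $dy$ is Lebesgue measure on $\CC$. Moreover, the four directions are $\nu$-almost surely distinct.
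\end{lemma}
\begin{proof}
We first show that $m_\infty$ is not concentrated at a single point $z_0$. There is a regular vertex at distance exactly $r$ from $w_k$. Either it or $w_k$ has magnified distance at least $1/2-o(1)$ from $z_0$, and at least $\sqrt N$ lines pass within $2r$ of each. By Lemma \ref{lem:count}(c), $\rho$ gives positive mass to lines missing $z_0$. Since $\rho$ is not carried by a single direction, these lines produce crossings of positive mass away from $z_0$.

Write $\rho=\mu_0(dx)\sigma_x(dy)$, with $\mu_0$ finite and each $\sigma_x$ a nonzero Radon measure. Compare the disintegrations over pairs of directions of $\rho\otimes\rho$ and of $\Theta=m_\infty\otimes\nu$. (To work with finite measures, multiply both by a Gaussian in the intercepts.) Off the diagonal, the pair marginal of $\nu$ is equivalent to $\mu_0\otimes\mu_0$, and for almost all $x\neq x'$,
\begin{equation}\label{eq:product}
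(p_x,p_{x'})_*m_\infty\ \text{ is a positive multiple of }\ \sigma_x\otimes\sigma_{x'}.
\end{equation}
So there are four directions $a,b,c,d$, with non-real transcendental cross ratio, such that \eqref{eq:product} holds for all six pairs.

Let $G_x$ be the closed subgroup of $\CC$ generated by the differences of points of $\supp\sigma_x$. Write $p_c=\alpha p_a+\alpha_1p_b$. Compare \eqref{eq:product} for $(a,b)$ and for $(a,c)$, conditioning on the value $y$ of $p_a$. For $\sigma_a$-almost every $y$, the measure $\sigma_c$ is a fixed multiple of the image of $\sigma_b$ under $t\mapsto\alpha y+\alpha_1t$. By continuity this holds for all $y\in\supp\sigma_a$. Thus $\sigma_c$ is invariant under translation by $\alpha G_a$, and in particular $\alpha G_a\subset G_c$. Exchanging $a$ and $c$ shows that $\sigma_a$ is invariant under $\alpha^{-1}G_c$, and that $G_c=\alpha G_a$.

Repeating this with $p_c=\alpha'p_a+\alpha_1'p_d$ gives $G_c=\alpha'G_a$. So $G_a$ is invariant under multiplication by $\alpha/\alpha'$, which is a cross ratio of $a,b,c,d$. We have $G_a\neq0$, since otherwise $G_c=0$ as well and $m_\infty$ is concentrated at a point. If $G_a$ were discrete, $\alpha/\alpha'$ would be algebraic. So $G_a$ contains a real line, and since $\alpha/\alpha'$ is not real, $G_a=\CC$.

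It follows that $\sigma_a$, $\sigma_c$ and $m_\infty$ are multiples of Lebesgue measure. By \eqref{eq:product}, so is almost every $\sigma_x$. Finally, two lines that cross in a fixed ball at a small angle are close to each other. As $\rho$ has no atoms, the $\rho_k\otimes\rho_k$-measure of such pairs tends to zero as $k\to\infty$ and then the angle tends to zero. This proves the last assertion.
\end{proof}

Let $s(x,x')$ be the sine of the angle between two directions. Since $\mu$ is not concentrated at one direction, there is $c_0>0$ with $\int s(x,x')^2\mu(dx')\geq c_0$ for every $x$. The crossing points of $\rho$ with a fixed line of direction $x$ have exactly this constant density with respect to area.

\subsubsection*{Deforming the arrangement}
For large $k$, at most $M$ lines meet $B(4)$. Apply Lemma \ref{lem:deform} to them. The first order motion of a line $L$ is described by its normal velocity, a complex affine map $V_L:L\to L^\perp$. Each vertex $z\in B(4)$ moves with some velocity $\xi\in\CC^2$, and
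\begin{equation}\label{eq:velocity}
V_L(z)=P_L\xi\quad\text{for every line $L$ through }z,
\end{equation}
where $P_L$ is the projection onto $L^\perp$. Let $\|V_L\|$ be the supremum of $|V_L|$ on $L\cap B(5)$.

The infinitesimal projective transformations are the vector fields $\zeta(z)=a+Az+l(z)z$, where $a\in\CC^2$, $A$ is a matrix, and $l$ is a linear form. They move $L$ with normal velocity $P_L\zeta$ and do not change cross ratios. Subtracting such a motion preserves \eqref{eq:velocity}.

Fix $0<\varepsilon<\min(c_0,\beta'/(100H))$. Let $\tau_k\geq0$ be the least number such that, for some projective field $\zeta$, we have $\|V_L-P_L\zeta\|\leq\tau_k$ for all but at most $\varepsilon\sqrt N$ of the lines meeting $B(2)$. The minimum exists, as it is the least of finitely many distances to finite-dimensional subspaces.

We claim that $\tau_k>0$. Each vertex in \ref{ii} has a cross ratio with nonzero derivative. If $\tau_k=0$, each of these vertices must therefore lie on an exceptional line. At most $3^5H\sqrt N$ lines meet $B(2)$, so their total mass is at most $4\cdot3^5H\varepsilon N<12\beta'N$, contradicting \ref{ii}. After subtracting the optimal field and dividing by $\tau_k$, we may assume
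\begin{equation}\label{eq:normalized}
\tau_k=1,\ \text{ and this value is attained by }\zeta=0 .
\end{equation}

We now mark each line meeting $B(4)$ with $V_L$. We compactify the two-dimensional space of marks to a projective plane, so that an \textit{infinite} mark is a nonzero affine map up to scaling. Along a subsequence, the marked versions of $\rho_k$ and $\Theta_k$ converge to $\tilde\rho$ and $\tilde\Theta$, where we only keep vertices in $B(3)$. By Lemma \ref{lem:lebesgue}, each pair marginal of $\tilde\Theta$ is $\tilde\rho\otimes\tilde\rho$, restricted to pairs crossing in $B(3)$. The following holds for $\tilde\Theta$-almost every quadruple.
\begin{enumerate}[label=(V)]
\item\label{V} If two of the marks are finite, then all four are finite and satisfy \eqref{eq:velocity} for some $\xi$.
\end{enumerate}
Indeed, the two finite marks belong to lines with distinct directions, so they bound the velocities $\xi$ along an approximating sequence of vertices. An infinite mark on another line must then vanish at $z$. This is a null event, because a nonzero affine map has at most one zero, while $z$ is distributed according to area once the marked line is given.

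\subsubsection*{The limit is rigid}

\begin{lemma}\label{lem:rigid}
There is a projective field $\zeta$ such that $V_L=P_L\zeta$ for $\tilde\rho$-almost every marked line meeting $B(2)$.
\end{lemma}
\begin{proof}
We first bound the marks. By \eqref{eq:normalized}, the lines meeting $B(2)$ whose mark is infinite or has norm greater than $1$ have $\tilde\rho$-measure at most $\varepsilon$. Call these lines exceptional. Disintegrate $\tilde\Theta$ over its first marked line $L$, with respect to $\tilde\rho$, and suppose $L$ meets $B(1)$. The vertex $z$ has density at least $c_0$ on $L\cap B(2)$, a disc of area at least $3\pi$. The quadruples with $z$ in this disc and one of the other three lines exceptional have measure at most $3\varepsilon<3c_0$. So for a set of $z$ of area at least $1$, it happens with positive probability that none of the three is exceptional. By \eqref{eq:tight}, two of the three have $s^2\geq2/3$, which gives $|\xi|\leq3$. By \ref{V}, the map $V_L$ is finite and is bounded by $3$ on a set of area at least $1$. Hence $\|V_L\|\leq C$ for almost every marked line meeting $B(1)$.

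Next we show that the velocity of a vertex depends only on its position. Write $\tilde\rho=\mu(dx)\,dy\,\kappa_{x,y}(dV)$. For $z\in B(1)$ let $\mu_z=\mu(dx)\,\kappa_{x,p_x(z)}(dV)$, a measure on marked lines through $z$. The change of variables $z\mapsto(p_x(z),p_{x'}(z))$ has real Jacobian $s(x,x')^2$. So if we write $\tilde\Theta=\int\tilde\Theta_z\,dz$, then for almost every $z$ each pair marginal of $\tilde\Theta_z$ is
\begin{equation}\label{eq:slice}
\big(1-\tr(P_LP_{L'})\big)\,\mu_z(dL)\,\mu_z(dL').
\end{equation}
The matrix $\int P_L\,d\mu$ is invertible. Define a bounded measurable vector field $\zeta$ on $B(1)$ by
\begin{equation*}
\int G_L\,\mu_z(dL)=0,\qquad\text{where }G_L=V_L(z)-P_L\zeta(z).
\end{equation*}
On a quadruple at $z$ we have $G_i=P_i(\xi-\zeta(z))$. Tightness gives $\sum G_i=2(\xi-\zeta(z))$ and $\sum|G_i|^2=2|\xi-\zeta(z)|^2$, and therefore
\begin{equation*}
\sum_i|G_i|^2=\sum_{i\neq j}\langle G_i,G_j\rangle .
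\end{equation*}
Integrating this against $\tilde\Theta_z$ and using \eqref{eq:slice},
\begin{equation}\label{eq:hodge}
\int\sum_i|G_i|^2\,d\tilde\Theta_z=12\Big|\int G_L\,d\mu_z\Big|^2-12\Big|\int P_L\otimes G_L\,d\mu_z\Big|^2\leq0 .
\end{equation}
Each one-line marginal of $\tilde\Theta_z$ is equivalent to $\mu_z$, so $G_L=0$ for $\mu_z$-almost every $L$. By Fubini's theorem, almost every marked line satisfies $V_L=P_L\zeta$ almost everywhere on $L\cap B(1)$.

Now we show that $\zeta$ is projective. For $\mu$-almost every direction, spanned by a vector $e$, the function $\det(e,\zeta)$ is complex affine along almost every line of that direction. So in the sense of distributions on $B(1)$,
\begin{equation}\label{eq:pde}
\det\big(e,\ \bar e_1\bar\partial_1\zeta+\bar e_2\bar\partial_2\zeta\big)=0,\qquad\det\big(e,\ (e_1\partial_1+e_2\partial_2)^2\zeta\big)=0 .
\end{equation}
The marginals of $\nu$ are absolutely continuous with respect to $\mu$, so \eqref{eq:pde} holds for four directions with non-real cross ratio. These do not lie on a circle in $\PP\CC^1$, so the four matrices $ee^*$ are linearly independent. The first equation then shows that $\zeta$ is holomorphic. The second is a cubic form in $e$ with four distinct roots, so it vanishes identically:
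\begin{equation*}
\partial_1^2\zeta_2=\partial_2^2\zeta_1=0,\qquad\partial_1^2\zeta_1=2\partial_1\partial_2\zeta_2,\qquad\partial_2^2\zeta_2=2\partial_1\partial_2\zeta_1 .
\end{equation*}
Differentiating once more shows that all third derivatives of $\zeta$ vanish. The same equations then give $\zeta(z)=a+Az+l(z)z$.

It remains to pass from $B(1)$ to $B(2)$. Subtract the motion $\zeta$ from all marks. Suppose that $V_L=0$ for almost every line meeting $B(R)$, where $1\leq R\leq2$; we know this for $R=1$. Let $L$ have distance $\delta<1.2R$ from the origin, and consider vertices $z\in L$ with $|z|^2\leq\delta^2+0.1R^2$. These fill a disc in $B(3)$. By tightness, the squared distances from the origin to the other three lines at $z$ sum to $2|z|^2-\delta^2<2R^2$. So two of these lines meet $B(R)$, and almost surely have mark zero. By \ref{V}, for almost every such $L$ the mark $V_L$ is finite and vanishes almost everywhere on the disc. Thus $V_L=0$ for almost every line meeting $B(1.2R)$. Four such steps reach $B(2)$.
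\end{proof}

The lines tangent to $B(2)$ form a $\rho$-null set. So Lemma \ref{lem:rigid} and weak convergence show that $\|V_L-P_L\zeta\|\leq1/2$ for all but $o(\sqrt N)$ of the lines meeting $B(2)$ in the $k$th arrangement. This gives $\tau_k\leq1/2$ for large $k$, which contradicts \eqref{eq:normalized}. Theorem \ref{thm:main} follows.

\begin{remark}
The sign in \eqref{eq:hodge} comes from the fact that the crossing kernel $1-\tr(P_LP_{L'})$ is a constant minus a positive semidefinite kernel. This is the local form of the Hodge index theorem mentioned in the introduction. Translation invariance is what identifies the kernel.
\end{remark}

\begin{remark}
The deformation from Lemma \ref{lem:deform} exists only on a bounded piece of the arrangement. The whole set $S$ may well be rigid, with all of its cross ratios algebraic. We use only that their limiting distribution is not carried by a countable set.
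\end{remark}

\section{Conclusion}\label{sec:conclusion}
Theorem \ref{thm:main} shows that four-point lines, which are invisible to the inequalities of Hirzebruch and Langer, cannot account for almost all the lines of a complex point set. It would be very interesting to have a proof giving an explicit constant.

Theorem \ref{thm:langer} is equivalent to the incidence bound $\sum kt_k\geq n(n+3)/3$. The Fermat configurations attain it, but they have a third of their points on a line. We expect that long lines are the only way to come close.

\begin{conjecture}\label{conj:stability}
There is $c>0$ such that every large set of $n$ points in $\CC^2$ with at most $cn$ points on a line satisfies $\sum kt_k\geq(\frac13+c)n^2$.
\end{conjecture}

A counterexample would again have small total defect in \eqref{eq:defect}, so much of our setup applies. There are two new difficulties. Property \ref{T} fails at a vertex on only two lines, and the cross ratios could be real, in which case the group $G_a$ in Lemma \ref{lem:lebesgue} could be a real line.

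The main open problem remains the classification conjecture of \cite{C1,C2}.

\begin{conjecture}\label{conj:fermat}
Every sufficiently large Sylvester-Gallai configuration in $\CC^2$ is a Fermat configuration.
\end{conjecture}

Our argument does not reach this. It gets its contradiction from tightness, which ties cross ratios to angles and so forces them to vary. A general Sylvester-Gallai configuration need not be nearly extremal for Langer's inequality, and its three-point lines have no cross ratios. A proof along these lines would have to handle local pieces that are rigid, as well as pieces with only three directions, such as those coming from cubic curves.

\begin{thebibliography}{99}
\bibitem{Barthe} F. Barthe, \textit{On a reverse form of the Brascamp-Lieb inequality}, Invent. Math. 134 (1998), 335--361.
\bibitem{BNC} T. Bauer, S. Di Rocco, B. Harbourne, J. Huizenga, A. Lundman, P. Pokora and T. Szemberg, \textit{Bounded negativity and arrangements of lines}, Int. Math. Res. Not. (2015), 9456--9471.
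\bibitem{dBP} M. de Borbon and D. Panov, \textit{The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, preprint.
\bibitem{C1} A. Cohen, \textit{A Sylvester-Gallai result for concurrent lines in the complex plane}, arXiv:2007.03601.
\bibitem{C2} A. Cohen, \textit{Sylvester-Gallai configurations on algebraic curves in $\CC^2$}, arXiv:2508.21241.
\bibitem{DGOS} Z. Dvir, A. Garg, R. Oliveira and J. Solymosi, \textit{Rank bounds for design matrices with block entries and geometric applications}, Discrete Anal. (2018), Paper 5.
\bibitem{DSW} Z. Dvir, S. Saraf and A. Wigderson, \textit{Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma 2 (2014), e4.
\bibitem{H} F. Hirzebruch, \textit{Arrangements of lines and algebraic surfaces}, Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983, 113--140.
\bibitem{H2} F. Hirzebruch, \textit{Chern numbers of algebraic surfaces: an example}, Math. Ann. 266 (1984), 351--356.
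\bibitem{KLR} A. M. Kagan, Yu. V. Linnik and C. R. Rao, \textit{Characterization Problems in Mathematical Statistics}, Wiley, 1973.
\bibitem{KL} M. E. Kroeker and B. Lund, \textit{Ordinary lines, point degrees, and matroid density}, arXiv:2610.21415.
\bibitem{Langer} A. Langer, \textit{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. 86 (2003), 358--396.
\bibitem{Mattila} P. Mattila, \textit{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem{Melchior} E. Melchior, \textit{\"Uber Vielseite der projektiven Ebene}, Deutsche Math. 5 (1941), 461--475.
\bibitem{Solymosi} J. Solymosi, \textit{Dense arrangements are locally very dense. I}, SIAM J. Discrete Math. 20 (2006), 623--627.
\bibitem{Z} F. de Zeeuw, \textit{Spanned lines and Langer's inequality}, arXiv:1802.08015.
\end{thebibliography}

\end{document}
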